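# The shortest word containing all permutations has length $n^2-n(\log n)^{\Theta(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(n)$ be the least length of a word over $n$ letters that contains every permutation of the letters as a subsequence. The problem of determining $f(n)$ is due to Karp (1972). The deficit $n^2-f(n)$ was known only to lie between $(5/2-o(1))n$ and $O(n^{55/32})$. We prove that it lies between $\Omega(n\sqrt{\log n})$ and $O(n\log^9 n)$. This determines the second-order term of $f(n)$ up to a polylogarithmic factor and shows that it is not linear.

## 1. Introduction

A word over an alphabet $\Sigma$ is *complete* if every permutation of $\Sigma$ is a subsequence of it. Let $f(n)$ be the least length of a complete word when $|\Sigma|=n$, with $f(0)=0$. Determining $f(n)$ is Problem 36 in the list of Chvátal, Klarner and Knuth [5], where it is attributed to Karp. Engen and Vatter [6] survey its history.

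**Previous upper bounds.** Newey [9] proved $f(n)\le n^2-2n+4$. For large $n$, Zălinescu [14] improved this by one, and Radomirović [10] obtained $\lceil n^2-7n/3+19/3\rceil$. The best previous bound is due to Tan [12]:
$$f(n)\le n^2-\tfrac52n+O(n^{2/3}).$$

**Previous lower bounds.** Kleitman and Kwiatkowski [7] proved $f(n)\ge n^2-O_\varepsilon(n^{7/4+\varepsilon})$ in 1976. According to [13], Plaxton and Tan improved this in 2025 to
$$f(n)\ge n^2-O(n^{55/32}).$$

We improve the order of the second term in both bounds.

**Theorem 1.** *There is an absolute constant $C$ such that, for all sufficiently large $n$,*
$$n^2-Cn(\ln n)^9\ \le\ f(n)\ \le\ n^2-\tfrac13\,n\sqrt{\ln n}.$$

Thus $n^2-f(n)=n^{1+o(1)}$, while $(n^2-f(n))/n\to\infty$.

Newey proposed two competing exact formulas for $f$, one with a linear deficit and one with a deficit of about $n\log_2 n$. Both formulas are known to be false [13, 14]. Theorem 1 excludes every linear deficit, and shows that the order of growth in the second proposal is correct up to a polylogarithmic factor. We do not determine the exact power of the logarithm.

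**Method and credit.** Our starting point is the use of greedy embeddings by Adamson, Fleischmann, Huch, Manea, Sarnighausen-Cahn and Wiedenhöft [1]. They treat subsequences as paths under a next-occurrence map, and bound the number of absent subsequences by comparing such paths step by step. Karp's problem, which they do not consider, asks for absent subsequences *without repeated letters*.

For the lower bound, we run the greedy embeddings of the words $aaa\cdots$ in parallel, for all letters $a$. A path that is ahead of another can take over the other's continuation. We permit such exchanges at all dyadic scales, and show that this gives enough freedom to remove every repetition. For the upper bound, we build a word in which the greedy embedding of any permutation makes a separate short step for each of about $\sqrt{\log n}$ scales.

Several further ideas are borrowed.

- Mixing at all scales is in the spirit of unpredictable paths [4].
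- The extraction of cores in Section 4 is a spread approximation [2, 8].
- The final selection of a path uses pessimistic estimators [11]. It resembles rounding over dynamic programs [3], although we need the packing constraints to hold exactly.
- Induction by deleting a prefix and some letters is the classical approach to lower bounds for $f$; see [7, 9, 13].

The proofs use only standard tools: the Chernoff bound, Jensen's inequality and the max-flow min-cut theorem.

## 2. Greedy embeddings

Write $[m]=\{1,\dots,m\}$, and let $|w|_a$ be the number of occurrences of $a$ in $w$. For a fixed word $w$, a position $0\le p\le |w|+1$ and a letter $a$, put
$$\operatorname{nx}(p,a)=\min\bigl(\{i>p:w_i=a\}\cup\{|w|+1\}\bigr).$$
For the empty word $\varepsilon$, put $\operatorname{nx}(p,\varepsilon)=p$. These maps are nondecreasing in $p$.

The *greedy embedding* of $u_1\cdots u_k$ is the sequence $g_0=0$, $g_i=\operatorname{nx}(g_{i-1},u_i)$. The word $u$ is *absent* from $w$, meaning that it is not a subsequence of $w$, exactly when $g_k=|w|+1$.

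## 3. The upper bound

Let $n$ be large, and set
$$J=\left\lfloor\tfrac34\sqrt{\ln n}\right\rfloor,\qquad n_j=5^{J(J+1-j)},\qquad L_j=2Jn_j\qquad(1\le j\le J+1).$$
Since $n_1=5^{J^2}\le n^{0.91}$, we can partition the alphabet into groups $A_0,A_1,\dots,A_J$ with $|A_j|=n_j$ for $j\ge1$. Order the letters so that
$$A_J<A_{J-1}<\dots<A_0.$$

### The word

We define $2n$ *rows*, each an increasing list of letters. For $j\in[J]$, row $t$ belongs to the *$j$-epoch* numbered $\lceil t/L_j\rceil$.

Choose a bit $\xi(a,e)$ for each $a\in A_j$ and each $j$-epoch $e$, so that the following holds.

> **(R)** For every $j\in[J]$, all distinct $j$-epochs $e_1,\dots,e_k$ with $k\le2J$, and all bits $\delta_1,\dots,\delta_k$, at least $\frac12 4^{-J}n_j$ letters $a\in A_j$ satisfy $\xi(a,e_i)\ne\delta_i$ for every $i$.

Independent uniform bits satisfy (R) with positive probability. Indeed, each count is binomial with mean at least $4^{-J}n_j\ge(5/4)^J$, so each condition fails with probability at most $\exp(-(5/4)^J/8)$. There are at most $J(4n+1)^{2J}=\exp(O(J^3))$ conditions.

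The letters of $A_0$ appear in the even rows. For $j\ge1$, a letter $a\in A_j$ appears in row $t$ exactly when
$$t\equiv\xi(a,\lceil t/L_j\rceil)\pmod 2\qquad\text{or}\qquad L_j\mid t.$$
Every letter appears in at least one of any two consecutive rows. This follows from the parity rule if the rows share an epoch, and from the divisibility rule otherwise.

Let $w$ be the concatenation of the first $2n-J$ rows. Each $L_j$ is even, so the parity rules contribute at most $\lceil(2n-J)/2\rceil$ occurrences of each letter. The divisibility rule contributes at most $\sum_{j=1}^J 2n\,n_j/L_j=n$ further occurrences in total. Hence, for large $n$,
$$|w|\le n^2-\tfrac12Jn+\tfrac32n\le n^2-\tfrac13n\sqrt{\ln n}.$$

### The word is complete

Embed a permutation $\pi$ greedily in the concatenation of all $2n$ rows, and let $t_i$ be the row used for $\pi_i$. We have $t_1\le2$ and $t_{i+1}-t_i\le2$, so this embedding succeeds.

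A *run* is a maximal interval of indices along which $t_i$ increases by exactly $2$ at each step. If there are $K$ runs, then $t_n\le2n-(K-1)$. It therefore suffices to prove $K\ge J+1$. Suppose that $K\le J$.

If $t_{i+1}=t_i+2$, then $\pi_{i+1}$ is missing from row $t_i+1$, so it appears in row $t_i$. By greediness, it appears there before $\pi_i$. Thus $\pi$ decreases along each run. In particular, a run visits the groups in the order $A_0,A_1,\dots,A_J$, possibly skipping some.

For $j\in[J]$, a *$j$-piece* is a nonempty set consisting of all indices in a given run whose letters lie in $A_j$ and whose rows lie in a given $j$-epoch. The rows of a piece are distinct and have the same parity. The letters of $A_j$ in one run span fewer than $2n_j\le L_j$ rows, so they form at most two pieces. There are therefore at most $2J$ $j$-pieces. Call a $j$-piece *large* if it has more than $L_{j+1}$ indices.

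**Claim.** *For every $j\in[J]$, two large $j$-pieces lie in the same $j$-epoch.*

Suppose not. Apply (R) to the epochs and row parities of the large $j$-pieces. This gives at least $\frac124^{-J}n_j$ letters of $A_j$. A large piece contains at most one of them, because such a letter can occur in it only in the row divisible by $L_j$. Every other piece contains at most $L_{j+1}$ of them. Each of these letters lies in some piece, so
$$\tfrac124^{-J}n_j\le2JL_{j+1}=4J^25^{-J}n_j.$$
This is false for large $J$, which proves the claim.

For each $j$, fix two such pieces. They belong to different runs. Let $v_j\in\{2,\dots,K\}$ be the number of the run containing the later one.

Suppose that $v_i=v_j$ with $i<j$. Run $v_j$ then contains a large $i$-piece, which comes after the earlier chosen $j$-piece and before the later one. All its rows therefore lie in a single $j$-epoch, which has at most $L_j$ rows. But it occupies more than $L_{i+1}\ge L_j$ rows, a contradiction.

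So $v_1,\dots,v_J$ are distinct, contradicting $K\le J$. This proves the upper bound in Theorem 1. $\square$

## 4. Paths without repeated letters

In Sections 4 and 5, $\Sigma$ has $r$ letters, where $r$ exceeds a sufficiently large absolute constant. Put $\ell=\log_2r$, and let $q$ be the power of two with
$$\frac r{4000\ell^7}<q\le\frac r{2000\ell^7}.$$
For $1\le t<q$, put $q_t=q/2^{\nu(t)}$, where $2^{\nu(t)}$ is the largest power of two dividing $t$. Each $q_t$ is an integer, and $q_t\ge2$.

A *layered system* consists of disjoint sets $E_1,\dots,E_m$ of a common size $N\le r^4$, where $m=2^h$ and $2\le m\le q$. Each element has a *label* in $\Sigma\cup\{\varepsilon\}$ and a *cost* in $[0,2]$. We require two properties.

- **(L1)** Each letter of $\Sigma$ labels at most $5N/r$ elements of each layer.
- **(L2)** For $1\le t<m$ there are maps $\operatorname{out}:E_t\to[q_t]$ and $\operatorname{in}:E_{t+1}\to[q_t]$, all of whose fibres have size $N/q_t$.

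Put $\operatorname{in}=1$ on $E_1$ and $\operatorname{out}=1$ on $E_m$. A *path* over an interval $I\subseteq[m]$ is a sequence $(e_t)_{t\in I}$ with $e_t\in E_t$ and $\operatorname{out}(e_t)=\operatorname{in}(e_{t+1})$ whenever $t,t+1\in I$. Its cost is the sum of the costs of its elements. Let
$$W=\frac1N\sum_{t=1}^m\sum_{e\in E_t}\operatorname{cost}(e).$$

**Proposition 2.** *Every layered system has a path over $[m]$ of cost at most $W+2$ on which no letter of $\Sigma$ occurs twice.*

The proof first groups paths into *types*, working up the dyadic tree. Each type has a small *core* of letters that all its paths use, and only types with disjoint cores are joined. It then works down the tree and selects a single path.

### 4.1. A coupling lemma

**Lemma 3.** *Let $p,p'$ be probability distributions on finite sets $X,X'$, and declare some pairs in $X\times X'$ forbidden. Suppose that, for every element of either set, its forbidden partners have total probability at most $1/4$. Then there is a coupling $\kappa$ of $p$ and $p'$ that vanishes on forbidden pairs and satisfies $\kappa(x,x')\le2p(x)p'(x')$.*

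*Proof.* Join a source to each $x$ with capacity $p(x)$, and each $x'$ to a sink with capacity $p'(x')$. Give each allowed pair capacity $2p(x)p'(x')$. We need a flow of value $1$. By max-flow min-cut, it suffices to show that the capacity from $A\subseteq X$ to $B\subseteq X'$ is at least $p(A)+p'(B)-1$.

This is trivial unless one of the two probabilities exceeds $1/2$. By symmetry assume $p'(B)>1/2$. The capacity is then at least
$$2p(A)\bigl(p'(B)-\tfrac14\bigr)\ge p(A)p'(B)\ge p(A)+p'(B)-1.\qquad\square$$

### 4.2. Types

We begin the proof of Proposition 2. Round all costs up to multiples of $1/r$. This increases the average total cost from $W$ to at most $W+1$.

The *signature* of a path consists of the in-value of its first element, the out-value of its last element, and its cost. Over any interval there are at most $r^2(2r^2+1)\le r^5$ signatures.

Set
$$\eta=r^{-9},\qquad\theta=\ell^{-5},\qquad H=\lceil10\ell\rceil,\qquad G_j=\frac{2^j}{8\ell q}\Bigl(1+\frac1{2\ell}\Bigr)^j.$$
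Since $h\le\ell$ and $2^h\le q$, for $0\le j\le h$ we have
$$G_j\le\frac{2^j}{4\ell q}\le1.\tag{1}$$

Call $\varphi:\Sigma\to[0,\infty)$ *admissible* if
$$\sum_{a\in\Sigma}(e^{\varphi(a)}-1)\le4H/\theta.$$
Put $\varphi(\varepsilon)=0$. For a path $x$, let $\varphi(x)$ be the sum of $\varphi$ over its labels, counted with multiplicity. For a set $S$ of letters, let $\varphi(S)=\sum_{a\in S}\varphi(a)$.

A *dyadic interval of level $j$* is a set $\{i2^j+1,\dots,(i+1)2^j\}\subseteq[m]$. For each such interval $I$ we construct finitely many *types*. A type $\alpha$ has a mass $\mu(\alpha)>0$, a probability distribution $\mathsf P_\alpha$ on paths over $I$, and a core $C(\alpha)\subseteq\Sigma$. Write $\mu_I=\sum_\alpha\mu(\alpha)\mathsf P_\alpha$. The following properties will hold.

- **(T1)** All paths in the support of $\mathsf P_\alpha$ have the same signature, and each contains every letter of $C(\alpha)$.
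- **(T2)** $|C(\alpha)|<H$ and $\mu(\alpha)\ge\eta\theta^H$.
- **(T3)** The paths through any given element have $\mu_I$-measure at most $1/N$. The total mass of $\mu_I$ is at least $1-(2^j-1)r^{-4}$.
- **(T4)** $\int(e^{\varphi(x)}-1)\,d\mu_I(x)\le G_j$ for every admissible $\varphi$.

By (T1), we may speak of the in-value, out-value and cost of a type. By (T3), the total mass of $\mu_I$ lies in $[1-r^{-3},1]$.

**Level zero.** Each element is a type of mass $1/N$. Its core consists of its letter, or is empty if its label is $\varepsilon$. Properties (T1)–(T3) are immediate. By (L1), the integral in (T4) is at most
$$\frac5r\cdot\frac{4H}\theta\le\frac{220\ell^6}r\le\frac1{8\ell q}=G_0.$$

**Joining two intervals.** Let $I$ have level $j+1$, with left half $I'$ and right half $I''$. Let $t$ be the last index of $I'$, so that $q_t=q/2^j$.

For $v\in[q_t]$, let $M'_v$ be the total mass of the types over $I'$ with out-value $v$. Let $M''_v$ be the total mass of the types over $I''$ with in-value $v$. By (L2) and (T3), all these masses are at most $1/q_t$. Each of the two families sums to at least $1-r^{-3}$. Hence
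$$M'_v,\ M''_v\ \ge\ \frac1{q_t}-r^{-3}\ \ge\ \frac1{2q_t}.$$

Fix $v$, and normalize the masses on each side to obtain two probability distributions on types. By (L1), (T1) and (T3), in either distribution a given letter lies in the core with probability at most
$$2^j\cdot\frac5r\cdot2q_t=\frac{10q}r.$$
Forbid a pair of types if their cores intersect. Since $10Hq/r\le1/4$, Lemma 3 gives a coupling $\kappa_v$. Give a pair $(\beta,\gamma)$ meeting at $v$ the weight
$$\lambda(\beta,\gamma)=\min(M'_v,M''_v)\,\kappa_v(\beta,\gamma).$$
From now on we consider only pairs of positive weight. These have matching values at the junction and disjoint cores. Moreover,
$$\sum_\gamma\lambda(\beta,\gamma)\le\mu(\beta),\qquad
\sum_\beta\lambda(\beta,\gamma)\le\mu(\gamma),\qquad
\lambda(\beta,\gamma)\le4q_t\,\mu(\beta)\mu(\gamma).\tag{2}$$
Their total weight is at least
$$\sum_v\bigl(M'_v+M''_v-1/q_t\bigr)\ge1-2(2^j-1)r^{-4}.\tag{3}$$

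Let $\bar\lambda=\sum\lambda(\beta,\gamma)\,\mathsf P_\beta\times\mathsf P_\gamma$, regarded as a measure on paths over $I$ by concatenation. We use the identity
$$e^{x+y}-1=(e^x-1)+(e^y-1)+(e^x-1)(e^y-1).$$
Together with (1), (2) and (T4) for the two halves, it gives, for every admissible $\varphi$,
$$\int(e^{\varphi(x)}-1)\,d\bar\lambda(x)\le2G_j+4q_tG_j^2\le2G_j\Bigl(1+\frac1{2\ell}\Bigr)=G_{j+1}.\tag{4}$$

**Grouping pairs into types.** Each pair determines a signature over $I$. Say that $(\beta,\gamma)$ *uses* a letter if that letter belongs to $C(\beta)\cup C(\gamma)$. For each signature, repeat the following procedure while the unassigned pairs with that signature have total weight at least $\eta$.

1. Let $\mathcal A$ be the set of these unassigned pairs, and let $C=\varnothing$.
2. While there is a letter $a\notin C$ such that the pairs in $\mathcal A$ using $a$ have weight at least $\theta\lambda(\mathcal A)$, add $a$ to $C$ and restrict $\mathcal A$ to those pairs.
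3. Assign the pairs of $\mathcal A$ to a new type $\alpha$, with core $C$ and mass $\lambda(\mathcal A)$.

The *children* of $\alpha$ are a random pair $(\beta,\gamma)\in\mathcal A$, chosen with probability proportional to $\lambda$. To sample from $\mathsf P_\alpha$, choose the children and concatenate independent samples from $\mathsf P_\beta$ and $\mathsf P_\gamma$. Property (T1) follows.

Throughout step 2 we have $\lambda(\mathcal A)\ge\eta\theta^{|C|}$. Suppose that $|C|$ reaches $H$. The function equal to $\ln(2/\theta)$ on $C$ and zero elsewhere is admissible. For this function, the integral in (4) is at least
$$\eta\theta^H\bigl((2/\theta)^H-1\bigr)\ge\eta(2^H-1)>1,$$
contradicting (1) and (4). This proves (T2).

Discard the pairs left unassigned. Their total weight is at most $r^5\eta=r^{-4}$, and $\mu_I\le\bar\lambda$. Thus (2) and (3) give (T3), and (4) gives (T4). This completes the construction.

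For a type $\alpha$ of positive level, with random children $(\beta,\gamma)$, define the set of *new letters*
$$D_\alpha=\bigl(C(\beta)\cup C(\gamma)\bigr)\setminus C(\alpha).$$
By (T2) and the stopping rule in step 2,
$$|D_\alpha|\le2H,\qquad\Pr(a\in D_\alpha)\le\theta\quad\text{for every }a\in\Sigma.\tag{5}$$

### 4.3. Selecting a path

Put
$$\Lambda=\ln\frac{2r}{\eta\theta^H}=O(\ell\log\ell).$$
There are fewer than $2r$ dyadic intervals. By (T2) and (T3), there are at most $e^\Lambda$ types in all.

For each type $\alpha$ of positive level, define a *test*
$$\varphi_\alpha(a)=\theta^{-1}\Pr(a\in D_\alpha).$$
By (5), its values lie in $[0,1]$ and sum to at most $2H/\theta$. Since $e^x-1\le2x$ on $[0,1]$, every test is admissible.

For any test $\varphi$ and any type $\alpha$, let $Y_\varphi(\alpha)$ be the expectation of $\varphi(x)$ under $\mathsf P_\alpha$. Properties (T1), (T2) and (T4), with Jensen's inequality, give
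$$\varphi(C(\alpha))\le Y_\varphi(\alpha)\le\ln\Bigl(1+\frac1{\mu(\alpha)}\Bigr)\le\Lambda.\tag{6}$$
If $\alpha$ has random children $(\beta,\gamma)$, then by definition
$$\mathbb E\bigl[Y_\varphi(\beta)+Y_\varphi(\gamma)\bigr]=Y_\varphi(\alpha).\tag{7}$$

By (T3), the integral of the cost with respect to $\mu_{[m]}$ is at most $W+1$. So some type $\alpha_0$ over $[m]$ has cost at most
$$\frac{W+1}{1-r^{-3}}\le W+2,$$
where we used $W\le2r$.

A *frontier* $\mathcal F$ is a partition of $[m]$ into dyadic intervals, with one type chosen over each. We require that the out-value of each type equal the in-value of the next, and that the costs sum to the cost of $\alpha_0$. Replacing a type by a possible pair of its children gives another frontier. Define
$$b_j=\frac{(1+1/\ell)^j}{20\ell\Lambda},\qquad
\Phi(\mathcal F)=\sum_{\text{tests }\varphi}\exp\Bigl(\sum_{\alpha\in\mathcal F}b_{\operatorname{level}(\alpha)}Y_\varphi(\alpha)\Bigr).$$
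Note that $b_0\le b_j\le3b_0\le1$ for $j\le h$.

Call a frontier *good* if its cores are pairwise disjoint and $\Phi(\mathcal F)\le e^{2\Lambda}$. By (6), the frontier $\{\alpha_0\}$ is good.

**Claim.** *In a good frontier, any type $\alpha$ of level $j+1\ge1$ can be replaced by a pair of its children so that the frontier remains good.*

Let $S$ be the union of the current cores. For every test $\varphi$, goodness and (6) imply
$$\varphi(S)\le\sum_{\alpha'\in\mathcal F}Y_\varphi(\alpha')\le\frac{2\Lambda}{b_0}=40\ell\Lambda^2.$$
Applying this to $\varphi_\alpha$ gives
$$\Pr(D_\alpha\cap S\ne\varnothing)\le\theta\varphi_\alpha(S)\le40\ell^{-4}\Lambda^2\le\frac1{4\ell}.$$

Choose the children $(\beta,\gamma)$ conditioned on the event $\mathcal E=\{D_\alpha\cap S=\varnothing\}$. Their cores are disjoint from each other and contained in $C(\alpha)\cup D_\alpha$. They are therefore disjoint from all other cores in the frontier.

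It remains to control $\Phi$. Fix a test $\varphi$ and put $Z=b_j(Y_\varphi(\beta)+Y_\varphi(\gamma))$. By (6), $0\le Z\le6b_0\Lambda\le1/(3\ell)$. Using $e^Z-1\le Z(1+Z)$ and (7), we obtain
$$\mathbb E[e^Z\mid\mathcal E]
\le1+\frac{1+1/(3\ell)}{1-1/(4\ell)}\,b_jY_\varphi(\alpha)
\le1+b_{j+1}Y_\varphi(\alpha)
\le e^{b_{j+1}Y_\varphi(\alpha)}.$$
So no summand of $\Phi$ increases in conditional expectation. Some outcome in $\mathcal E$ therefore does not increase $\Phi$, which proves the claim.

Apply the claim until every type has level zero. The resulting frontier is a path of cost at most $W+2$. Its cores are disjoint, so no letter repeats. This proves Proposition 2. $\square$

## 5. Absent subsequences of small weight

We now apply Proposition 2 to greedy embeddings. Put
$$T=\lfloor10^{-6}r/\ell^8\rfloor.$$

**Proposition 4.** *Let $U$ be a word of length $rT$ over $\Sigma$. Give the letters weights $y_a\ge0$ with $\sum_ay_a=r$. Then some word with distinct letters and total weight at most $T+5$ is absent from $U$.*

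*Proof.* The map $\operatorname{nx}$ refers to $U$ throughout.

**Blocks.** Cut $U$ into blocks of length $\lfloor r/5\rfloor$, with the last possibly shorter. There are at most $6T$ blocks. Append empty blocks as needed. Block $k$ consists of the positions in $(x_{k-1},x_k]$, where $x_0=0$.

At least $r/2$ letters have weight at most $2$, and at most $r/5$ letters occur in any block. So for each $k$ there is an injection $\sigma_k$ from the letters occurring in block $k$ to the letters of weight at most $2$ that do not occur in it.

Let $m=2^h$ be the least power of two with $m\ge24T+1$. Then $m\le50T\le q$. There will be $m$ time steps. Step $1$ is an initial step, and steps $4k-2,\dots,4k+1$ belong to block $k$. Every nonempty block is finished by time $m$.

**Walkers.** Put
$$\omega_a=\lfloor r\max(0,2-y_a)\rfloor.$$
Since $y(2-y)\le1$ and $\sum_a(2-y_a)=r$, we have
$$\omega_a\le2r,\qquad\omega_ay_a\le r,\qquad\sum_a\omega_a\ge r^2-r.\tag{8}$$
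Create $q\omega_a$ *walkers* of letter $a$. Their total number $N$ is divisible by $q$ and is at most $r^4$.

At step $t$, a walker $s$ reads a label $c_t(s)\in\Sigma\cup\{\varepsilon\}$ and moves to a position $p_t(s)$. A walker of letter $a$ starts at $0$, reads $a$ at step $1$, and moves to $\operatorname{nx}(0,a)$. Suppose that $a$ occurs $i$ times in block $k$. The walker's four steps for that block are as follows.

- If $i\le4$, it stays in place for $4-i$ steps, reading $\varepsilon$. It then reads $a$ exactly $i$ times, moving by $\operatorname{nx}$.
- If $i\ge5$, it stays in place for two steps. It then reads $\sigma_k(a)$ and moves to $x_k$. Finally it reads $a$ and moves to $\operatorname{nx}(x_k,a)$.

In both cases the walker goes from $\operatorname{nx}(x_{k-1},a)$ to $\operatorname{nx}(x_k,a)$. In particular, $p_m(s)=|U|+1$ for every $s$. Since $\sigma_k(a)$ does not occur in block $k$, every step satisfies
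$$\operatorname{nx}\bigl(p_t(s),c_{t+1}(s)\bigr)\ge p_{t+1}(s).\tag{9}$$
The waiting steps come first, so we also have the following property.

> **(B)** If step $t+1$ belongs to block $k$, then $p_t(s)>x_{k-1}$ for every walker $s$. Moreover, $p_t(s)>x_k$ exactly when the letter of $s$ does not occur in block $k$.

Let $z$ be the total weight that a walker of letter $a$ reads in a block containing $i$ occurrences of $a$. Then $\omega_az\le ir$. For $i\le4$ this follows directly from (8). For $i\ge5$ we have $\omega_az\le\omega_a(2+y_a)\le5r\le ir$. Including the initial step, the average total weight read by a walker is therefore at most
$$\frac{r(r+|U|)}{r^2-r}=\frac{r(T+1)}{r-1}\le T+2.\tag{10}$$

**Exchanges.** Let $E_t$ be a copy of the set of walkers, initially labelled by $c_t$. For $1\le t<m$, sort the walkers by nondecreasing $p_t$. Divide them into consecutive classes $K_1,\dots,K_{q_t}$ of equal size, which depend on $t$. For a walker in $K_i$, define

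- the out-value of its copy in $E_t$ to be $i$;
- the in-value of its copy in $E_{t+1}$ to be $i+1$ if $i<q_t$, and $1$ if $i=q_t$.

A path thus passes from each class to the class just behind it, except that it passes from $K_1$ to $K_{q_t}$. We modify some labels to make this last transition valid.

Suppose that step $t+1$ belongs to block $k$. By (8), the walkers whose letters occur in this block form a fraction at most $(2r^2/5)/(r^2-r)\le1/2$ of all walkers. Since $q_t\ge2$, property (B) shows that no walker in $K_{q_t}$ has a letter occurring in block $k$. Each such walker has label $\varepsilon$ in $E_{t+1}$. Replace that label by the walker's own letter.

Give each element the weight of its label as its cost, with $\varepsilon$ costing zero. All costs are at most $2$, since $\omega_a>0$ implies $y_a<2$.

Property (L2) holds by construction. In a given layer, a letter $b$ labels only walkers of letter $b$ and walkers of at most one other letter, namely $\sigma_k^{-1}(b)$. By (8), these form a fraction at most $4/(r-1)\le5/r$. So (L1) holds.

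For each $0\le j<h$, there are $m/2^{j+1}$ indices $t<m$ with $\nu(t)=j$. The relabelling therefore increases the average total cost by at most
$$\sum_{t=1}^{m-1}\frac2{q_t}=\frac{hm}q\le\ell\cdot50T\cdot\frac{4000\ell^7}r\le1.$$
Together with (10), this gives $W\le T+3$.

**The absent word.** Proposition 2 gives a path of cost at most $T+5$ with no repeated letter. Let $s_1,\dots,s_m$ be its walkers. Let $g_t$ be the position reached by greedily reading its first $t$ labels. We prove by induction that $g_t\ge p_t(s_t)$. Equality holds for $t=1$.

If $s_{t+1}\in K_i$ with $i<q_t$, then $s_t\in K_{i+1}$. Hence
$$g_t\ge p_t(s_t)\ge p_t(s_{t+1}).$$
The label of $s_{t+1}$ in $E_{t+1}$ was not modified, so monotonicity and (9) give $g_{t+1}\ge p_{t+1}(s_{t+1})$.

If $s_{t+1}\in K_{q_t}$, its label is its own letter $a$, which does not occur in the current block $k$. By (B), $g_t>x_{k-1}$. Hence
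$$g_{t+1}=\operatorname{nx}(g_t,a)\ge\operatorname{nx}(x_{k-1},a)=p_{t+1}(s_{t+1}).$$

Thus $g_m=|U|+1$, and the word spelled by the path is absent from $U$. $\square$

We also need weights of either sign.

**Corollary 5.** *Let $U$ be as above, and put $k=T+5$. For every $z:\Sigma\to\mathbb R$ there is a nonempty set $A\subseteq\Sigma$ such that some permutation of $A$ is absent from $U$ and*
$$z(A)\le\frac kr\,z(\Sigma).$$

*Proof.* Write $z=z^+-z^-$ for the positive and negative parts. After scaling, Proposition 4 gives an absent word $u$ with distinct letters and $z^+$-weight at most $(k/r)z^+(\Sigma)$. If $z^+=0$, apply the proposition with all weights equal to $1$. The word $u$ is nonempty because it is absent.

Append to $u$ all letters of negative weight that it does not already contain. The resulting word is still absent. Since $k\le r$, its set of letters $A$ satisfies
$$z(A)\le\frac kr\,z^+(\Sigma)-z^-(\Sigma)\le\frac kr\,z(\Sigma).\qquad\square$$

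## 6. The lower bound

Choose $r_0$ so that Corollary 5 holds and $k=T+5\le r/2$ for all $r\ge r_0$. For a large constant $K\ge r_0$ and real $x\ge0$, define
$$d(x)=K\bigl(\ln(x+e^8)\bigr)^9,\qquad F(x)=x\max\bigl(0,x-d(x)\bigr).$$

The function $d$ is increasing and concave. So $\max(0,x-d(x))$ is convex, nonnegative and zero at $0$, and hence nondecreasing. Therefore $F$ is a product of two nonnegative nondecreasing convex functions, and is convex.

Since $k\ge10^{-6}r/(\log_2r)^8$, we can choose $K$ so large that, for all $r\ge r_0$,
$$d(r)-d(r-k)\ge k\,d'(r)=\frac{9Kk\,(\ln(r+e^8))^8}{r+e^8}\ge5.\tag{11}$$

We prove $f(r)\ge F(r)$ by induction on $r$. For $r<r_0$ we have $F(r)=0$.

Let $r\ge r_0$, and let $w$ be a complete word on $r$ letters. We have $|w|\ge rT$, since otherwise we could extend $w$ to a complete word of length $rT$, contradicting Proposition 4. Write $w=UV$ with $|U|=rT$.

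Let $c$ be the slope of a supporting line of $F$ at $r-k$. Apply Corollary 5 with $z(a)=c-|V|_a$. We obtain a nonempty set $A$ and a permutation $u$ of $A$, absent from $U$, such that
$$c|A|-\sum_{a\in A}|V|_a\le ck-\frac kr|V|.\tag{12}$$

For every permutation $v$ of $\Sigma\setminus A$, the word $uv$ is a subsequence of $UV$. Since $u$ is absent from $U$, the word $v$ is a subsequence of $V$. Deleting the letters of $A$ from $V$ therefore leaves a complete word on $r-|A|$ letters. The induction hypothesis, convexity and (12) give
$$\begin{aligned}
|V|&\ge\sum_{a\in A}|V|_a+F(r-|A|)\\
&\ge\sum_{a\in A}|V|_a+F(r-k)+c(k-|A|)\\
&\ge F(r-k)+\frac kr|V|.
\end{aligned}$$
It follows that
$$|V|\ge\frac r{r-k}F(r-k)\ge r\bigl(r-k-d(r-k)\bigr).$$
Using $k=T+5$ and (11), we conclude that
$$|w|=rT+|V|\ge r\bigl(r-5-d(r-k)\bigr)\ge r\bigl(r-d(r)\bigr).$$
As $|w|\ge0$, this gives $|w|\ge F(r)$ and completes the induction.

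Hence $f(n)\ge n^2-O(n\log^9n)$. Together with Section 3, this proves Theorem 1. $\square$
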